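\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[title]{appendix}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Strong half-space theorems for $H$-hypersurfaces\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that a properly immersed hypersurface of $\R^{n+1}$ with mean curvature $|H_M|\le H$ cannot lie in a mean convex side of a properly immersed hypersurface with $H_N\ge H>0$. This extends the theorem of Ros and Rosenberg from $\R^3$ to all dimensions, with no assumption on the curvature or the volume growth of the hypersurfaces. The result holds in every complete manifold with non-negative Ricci curvature and bounded sectional curvature, and comes with a maximum principle at infinity. We also show that a stochastically complete $M$ in the mean convex side must accumulate on all of $N$, and that this can happen. Finally, we give a sharp lower bound for the volume between two disjoint minimal hypersurfaces of $\R^{n+1}$.
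\end{abstract}

\section{Introduction}

The strong half-space theorem of Hoffman and Meeks \cite{HM} asserts that parallel planes are the only disjoint pairs of properly immersed minimal surfaces in $\R^3$. It fails in $\R^{n+1}$ for $n\ge3$, where the catenoid fits in a slab. Its counterpart for surfaces of constant mean curvature $H>0$, or $H$-surfaces, is due to Ros and Rosenberg \cite{RR}. See also de Lima and Meeks \cite{LM} for surfaces of bounded mean curvature.

\begin{theorem}[Ros--Rosenberg]\label{thm:RR}
No properly embedded $H$-surface of $\R^3$ is contained in the mean convex side of another one.
\end{theorem}

Both theorems are proved by placing a stable surface between the two given ones. In higher dimensions this leads to do Carmo's question on the existence of complete stable $H$-hypersurfaces in $\R^{n+1}$. These have been excluded for $n\le4$ (see \cite{ENR}), recently for $n\le 6$ (see Wang \cite{Wang}), and by Niu \cite{Niu} for all $n$ among smooth properly embedded hypersurfaces. The scheme of \cite{RR} is therefore available in $\R^{n+1}$ for $n\le6$. From $n=7$ on, the interposed hypersurface may be singular, and these theorems, as stated, do not apply.

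A second approach uses potential theory, at the price of assuming bounded curvature, parabolicity or a growth condition \cite{BJP,GLMM,Mazet,SS}. Bessa, Jorge and Pessoa \cite{BJP} considered a surface $M$ in the mean convex side of a proper surface $N\subset\R^3$ with bounded curvature. They ruled out recurrent $M$ when $\sup|H_M|\le\inf H_N$, and stochastically complete $M$ when the inequality is strict. In the case of equality they obtained only $\dist(M,N)=0$. They also suggested that such results should persist for hypersurfaces of manifolds with non-negative Ricci curvature, curvature bounded from below and positive injectivity radius.

We show that, unlike the theorem of Hoffman and Meeks, Theorem \ref{thm:RR} holds in every dimension. Throughout, $X$ is a complete connected Riemannian manifold of dimension $n+1\ge3$ with
\begin{equation}\label{eq:X}
\Ric_X\ge0\qquad\text{and}\qquad |K_X|\le\Lambda<\infty .
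\end{equation}
Hypersurfaces are smooth and, unless otherwise stated, without boundary. Mean curvature is the sum of the principal curvatures.

\begin{definition}
Let $N$ be properly immersed in $X$, with mean curvature vector of length $H_N>0$. A component $\Omega$ of $X\setminus N$ is a \emph{mean convex side} of $N$ if, whenever a small geodesic ball in $\Omega$ touches $N$ at a point $y$, the mean curvature vector at $y$ of some sheet of $N$ points into the ball.
\end{definition}

For embedded separating hypersurfaces this is the usual notion; compare \cite[Def.~1.6]{BJP}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X$ satisfy \eqref{eq:X} and let $N$ be properly immersed in $X$ with $H_N\ge H>0$. Then no hypersurface $M$ properly immersed in $X$ with $|H_M|\le H$ lies in a mean convex side of $N$. In particular, for every $n\ge2$, no properly embedded $H$-hypersurface of $\R^{n+1}$ lies in the mean convex side of another one.
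\end{theorem}

\begin{remark}
Parallel hyperplanes show that $H>0$ is needed, and nested horospheres show that $\Ric_X\ge0$ cannot be dropped. We do not know whether the bound on $K_X$ is necessary.
\end{remark}

Our second result describes what happens when properness is replaced by a stochastic hypothesis.

\begin{theorem}\label{thm:stoch}
Let $X$ satisfy \eqref{eq:X}. Let $\Omega\subset X$ be an open set bounded by a connected properly embedded hypersurface $N$ with $H_N\ge H>0$ for the inner normal. Let $M$ be a connected hypersurface immersed in $\Omega$ with $|H_M|\le H$.
\begin{itemize}
\item[a)] If $M$ is stochastically complete, then $H_N\equiv H$ and the closure of $M$ contains $N$.
\item[b)] $M$ is not recurrent.
\end{itemize}
\end{theorem}

Recall that $M$ is recurrent if its positive superharmonic functions are constant, and stochastically complete if its Brownian motion has infinite lifetime. The first property implies the second, and neither requires geodesic completeness \cite{Gr}. For embedded $N$, Theorem \ref{thm:stoch} removes the curvature bound on $N$ from the case $\inf H_N>0$ of \cite[Thms.~1.7 and 1.9]{BJP}. It also replaces $\dist(M,N)=0$ by $N\subset\overline M$. This last alternative does occur, already for the unit sphere.

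\begin{theorem}\label{thm:ex}
There is a complete and stochastically complete disc immersed in the open unit ball of $\R^3$ with $|H_M|<2$.
\end{theorem}

Thus the equality case of \cite[Thm.~1.9]{BJP} cannot be improved to a non-existence statement. The example, given in the Appendix, does not have constant mean curvature.

For $H=0$ our method says how close two disjoint minimal hypersurfaces can be. By the \emph{region between} two disjoint closed sets we mean the union of those components of the complement of their union whose closures meet both sets.

\begin{theorem}\label{thm:min}
Let $M$ and $N$ be disjoint properly immersed minimal hypersurfaces of $\R^{n+1}$, with $M$ connected and not flat. For $\sigma>\dist(M,N)$, let $O_\sigma$ be the set of points $z$ in the region between them with $\dist(z,M)+\dist(z,N)<\sigma$. Then
\[
\liminf_{R\to\infty}R^{-2}\vol(O_\sigma\cap B_R)>0 .
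\]
\end{theorem}

The exponent is sharp for every $n\ge3$. Indeed, the catenoid approaches each of its asymptotic hyperplanes at the rate $|x|^{2-n}$, so this pair has $\vol(O_\sigma\cap B_R)=O(R^2)$ for small $\sigma$.

Finally, Theorem \ref{thm:main} is the boundaryless case of a maximum principle at infinity. In $\R^3$ such principles were proved in \cite{LM,MR,RR}, and in \cite[Thm.~1.11]{BJP} for parabolic $M$.

\begin{theorem}\label{thm:mpi}
Let $X$ and $N$ be as in Theorem \ref{thm:main}. Let $M$ be a hypersurface with boundary, possibly non-compact, properly immersed in $X$ with $|H_M|\le H$ and contained in a mean convex side of $N$. Then $\dist(M,N)=\dist(\partial M,N)$.
\end{theorem}

The proofs use no stable hypersurface. Let $d_1,d_2$ be the distance functions to $N$ and $M$. The superharmonicity of $d_1+d_2$ underlies the classical theorems of Frankel and Kasue type \cite{Fr,Ka} and the splitting theorem \cite{CG}, where this function attains its minimum. Here it may tend to zero at infinity at an arbitrary rate. The key point is that its gradient is orthogonal to that of $d_1-d_2$. One can therefore integrate by parts along the equidistant set $\{d_1=d_2\}$ with no error term. Doing so twice shows that the volume between $M$ and $N$ grows faster than any polynomial, which \eqref{eq:X} forbids. The idea of estimating a hypersurface by the volume next to it is familiar from \cite{MR}.

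\section{Proof of Theorems \ref{thm:main} and \ref{thm:mpi}}\label{sec:main}

We prove a statement about closed sets, using a variant of White's $(m,h)$-sets \cite{Wh}.

\begin{definition}
A closed set $A\subset X$ is an \emph{$h$-barrier} at $y\in A$ if every smooth function $f$ near $y$ with $f\le0$ on $A$, $f(y)=0$ and $|\nabla f(y)|=1$ satisfies $\tr_{\nabla f^\perp}\Hess f\le-h$ at $y$.
\end{definition}

If a hypersurface $\Sigma\subset A$ contains $y$ in its interior, then $f|_\Sigma$ has a maximum at $y$. Hence $T_y\Sigma=\nabla f^\perp$ and
\[
0\ge\triangle_\Sigma f=\tr_{\nabla f^\perp}\Hess f+\langle\vec H_\Sigma,\nabla f\rangle\quad\text{at }y .
\]
So a properly immersed $M$ with $|H_M|\le H$ is a $(-H)$-barrier away from $\partial M$. Likewise, if $\Omega$ is a mean convex side of $N$ and $H_N\ge H$, then $X\setminus\Omega$ is an $H$-barrier at all its points, because $\{f>0\}\subset\Omega$ contains a small ball touching $N$ at $y$. Theorems \ref{thm:main} and \ref{thm:mpi} are thus special cases of the next one, in which the distance to the empty set is $+\infty$.

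\begin{theorem}\label{thm:closed}
Let $X$ satisfy \eqref{eq:X}, let $H>0$, and let $A_1,A_2\subset X$ be disjoint non-empty closed sets. Suppose that $A_1$ is an $H$-barrier outside $\Gamma_1\subset A_1$ and that $A_2$ is a $(-H)$-barrier outside $\Gamma_2\subset A_2$. Then
\[
\dist(A_1,A_2)=\min\{\dist(\Gamma_1,A_2),\dist(A_1,\Gamma_2)\}.
\]
\end{theorem}

If this fails, there is a number $\sigma>\dist(A_1,A_2)$ such that
\begin{itemize}
\item[(B)] $A_1$ is an $H$-barrier at its points at distance less than $\sigma$ from $A_2$, and $A_2$ is a $(-H)$-barrier at its points at distance less than $\sigma$ from $A_1$.
\end{itemize}
We derive a contradiction in four steps. The first three use only (B) and $H\ge0$. Set
\[
d_i=\dist(\cdot,A_i),\quad s=d_1+d_2,\quad u=d_1-d_2,\quad W=\{s<\sigma\}\setminus(A_1\cup A_2).
\]
Note that $s>0$ everywhere and $|u|=s$ on $A_1\cup A_2$. Outside $A_i$ the function $d_i$ is locally semiconcave \cite{MM}. So $\nabla d_i$ is locally $BV$, and $\Hess d_i$ is a measure whose singular part is negative semidefinite. Since $|\nabla d_i|=1$ almost everywhere on $W$, we have
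\begin{equation}\label{eq:orth}
\langle\nabla s,\nabla u\rangle=0,\qquad|\nabla s|^2+|\nabla u|^2=4\qquad\text{a.e.\ on }W.
\end{equation}

\medskip\noindent{\bf Step 1:} The Laplacian of $d_i$ controls its Hessian.\medskip

\begin{lemma}\label{lem:dist}
Let $h_1=H$, $h_2=-H$ and $\mu_i=-\triangle d_i-h_i\,dV$. For every positive continuous function $L$ on $W$ we have, as measures on $W$,
\[
\mu_i\ge\frac{H^2d_i}{n+H\sigma}\,dV,\qquad
d_i|\Hess d_i|\le(L+d_i)\mu_i+\Big(\frac{d_i}{L}+\sqrt n\,\Lambda d_i^2\Big)dV .
\]
\end{lemma}

\begin{proof}
We omit the index $i$. The singular parts satisfy both inequalities because that of $\Hess d$ is negative semidefinite. It remains to compare densities at a point $z\in W$ where $d$ has a second order Taylor expansion and $\Hess d(\nabla d,\cdot)=0$. Almost every point is of this kind.

Let $t=d(z)$ and let $\gamma\colon[0,t]\to X$ be a minimizing geodesic from a point $y\in A$ to $z$. By (B), $A$ is an $h$-barrier at $y$. Let $Q$ be the restriction of $\Hess d(z)$ to $\gamma'(t)^\perp$. For $\theta>0$, take a smooth function lying below $d$ near $z$, with the same value and gradient at $z$ and with Hessian $\Hess d(z)-\theta\,\mathrm{Id}$. Near $z$, its level set $\Sigma_\theta$ is a smooth hypersurface at distance at least $t$ from $A$, with shape operator $Q-\theta\,\mathrm{Id}$ at $z$. So $\gamma$ is a shortest path from $y$ to $\Sigma_\theta$, and
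\[
J_\theta(V)=\int_0^t\big(|V'|^2-\langle R(V,\gamma')\gamma',V\rangle\big)-\langle QV(t),V(t)\rangle+\theta|V(t)|^2\ge0
\]
for all $\theta>0$ and all normal fields $V$ with $V(0)=0$. A focal point of $\Sigma_\theta$ on $\gamma([0,t))$ would give such a field with $J_\theta(V)=0$ and $V(t)\ne0$. Then $J_{\theta/2}(V)<0$, so there is no such focal point.

The hypersurfaces parallel to $\Sigma_\theta$ are therefore smooth along $\gamma$, and their shape operators solve $S'+S^2+R(\cdot,\gamma')\gamma'=0$ on $[0,t]$ with $S(t)=Q-\theta\,\mathrm{Id}$. Let $f$ be the signed distance to the one through $y$, with $\nabla f(y)=\gamma'(0)$. A point near $y$ with $f>0$ is at distance less than $t$ from $\Sigma_\theta$, so it is not in $A$. The barrier condition now gives $\tr S(0)\le-h$.

Put $e=-\tr S(t)-h$. Since $\Ric_X\ge0$, we have $(\tr S)'\le-|S|^2\le-(\tr S)^2/n$. Hence $ht<n$ and
\[
e\ge\int_0^t|S|^2,\qquad e\ge\frac{h^2t}{n-ht}\ge\frac{H^2t}{n+H\sigma}.
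\]
Moreover $|S'|\le|S|^2+\sqrt n\Lambda$, so $|S(t)|\le|S(r)|+e+\sqrt n\Lambda t$ for all $r\in[0,t]$. Integrating in $r$ and using $|S|\le L|S|^2+1/L$ with $L=L(z)$, we get
\[
t|S(t)|\le(L+t)e+t/L+\sqrt n\Lambda t^2 .
\]
As $\theta\to0$, $S(t)$ tends to $Q$ and $e$ tends to the density of $\mu_i$ at $z$.
\end{proof}

Let $\mu=\mu_1+\mu_2=-\triangle s$. Adding the inequalities of the lemma gives
\begin{align}
\mu&\ge\frac{H^2s}{n+H\sigma}\,dV&&\text{on }W,\label{eq:mu}\\
s|\Hess u|&\le4(L+s)\mu+4\Big(\frac sL+\sqrt n\Lambda s^2\Big)dV&&\text{on }W\cap\{|u|\le s/2\}.\label{eq:hess}
\end{align}

\medskip\noindent{\bf Step 2:} Integration by parts along the equidistant set.\medskip

Let $g\ge0$ be a smooth function on $\R$ with integral $1$ and support in $[-\delta,\delta]$, and let $G(t)=-\int_t^\infty g\in[-1,0]$. In integrals we write $g$ and $G$ for $g\circ u$ and $G\circ u$. No constant below depends on $g$ or $\delta$. Define the measure
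\[
dm=g\,s\,|\nabla u|^2\,dV .
\]

\begin{lemma}\label{lem:key}
For each integer $k\ge3$ there are $E_0,C>0$, depending only on $n$ and $k$, with the following property. Let $\varphi<\sigma$ be a smooth function on $X$ such that $K=\{s\le\varphi\}$ is compact, and set $v=\max\{\varphi-s,0\}$. Let $\varepsilon>0$ be an upper bound for $|\nabla\varphi|$ on $K$, and assume that
\[
E:=\varepsilon^2+\sigma\sup_K|\Hess\varphi|+\varepsilon\Lambda\sigma^2\le E_0 .
\]
If $4\delta\le\min_Ks$, then
\[
I:=\int g\,v^k\,d\mu+\int g\,v^{k-1}|\nabla s|^2dV\le CE\int v^{k-2}\,dm .
\]
\end{lemma}

\begin{proof}
All integrands are supported in $K\cap\{|u|\le\delta\}$, a compact subset of $W\cap\{|u|\le s/2\}$. In particular $I$ is finite. We test $\mu=-\triangle s$ against the Lipschitz function $g\,v^k$. By \eqref{eq:orth} the term containing $g'$ vanishes, and we get
\begin{equation}\label{eq:first}
\int g\,v^kd\mu+k\int g\,v^{k-1}|\nabla s|^2dV=k\int g\,v^{k-1}\langle\nabla s,\nabla\varphi\rangle\,dV .
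\end{equation}
To integrate the right-hand side by parts, consider the vector field
\[
Y=|\nabla u|^2\nabla\varphi-\langle\nabla u,\nabla\varphi\rangle\nabla u .
\]
On $K$ it satisfies $|Y|\le4\varepsilon$ and, by \eqref{eq:orth},
\begin{equation}\label{eq:Y}
\langle Y,\nabla u\rangle=0,\qquad\langle Y,\nabla s\rangle=(4-|\nabla s|^2)\langle\nabla s,\nabla\varphi\rangle .
\end{equation}
The Leibniz rule for bounded $BV$ functions \cite[\S3.10]{AFP} gives
\[
|\dv Y|\le C\big(|\Hess\varphi|\,dV+\varepsilon|\Hess u|\big).
\]
On $K$ put $\omega=s/\varphi\in(0,1]$, so that $v/\varphi=1-\omega$. Let $\Psi=\omega v^k$, extended by zero. Then
\[
\nabla\Psi=v^{k-1}\nabla s+\omega v^{k-1}\big((k-1+\omega)\nabla\varphi-(k+1)\nabla s\big).
\]
The first identity in \eqref{eq:Y} gives $\int g\langle\nabla\Psi,Y\rangle\,dV=-\int g\Psi\dv Y$. With the second one, this yields
\begin{equation}\label{eq:second}
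\begin{aligned}
4\int g\,v^{k-1}\langle\nabla s,\nabla\varphi\rangle\,dV\le{}&\int g\,\Psi\,|\dv Y|\\
&+C\int g\,v^{k-1}\big(\varepsilon|\nabla s|^2+\varepsilon\omega|\nabla s|+\varepsilon^2\omega\big)dV .
\end{aligned}
\end{equation}

Let $\theta\in(0,1)$. We have $\varepsilon\omega|\nabla s|\le\theta|\nabla s|^2+\theta^{-1}\varepsilon^2\omega$ and $\Psi|\Hess\varphi|\le E\omega v^{k-1}$. Applying \eqref{eq:hess} with $L=\theta\varphi/\varepsilon$, and using $s,v\le\varphi<\sigma$, we also have
\[
\varepsilon\Psi|\Hess u|=\frac{\varepsilon v^k}{\varphi}\,s|\Hess u|
\le4(\theta+\varepsilon)v^k\mu+4\big(\theta^{-1}\varepsilon^2+\sqrt n\,\varepsilon\Lambda\sigma^2\big)\omega v^{k-1}dV .
\]
Inserting these estimates in \eqref{eq:second} and \eqref{eq:first}, we find
\[
I\le C(\theta+\varepsilon)I+C\theta^{-1}E\int g\,\omega v^{k-1}dV .
\]
By \eqref{eq:orth} and $\omega v\le s$, we have $4\omega v^{k-1}\le v^{k-1}|\nabla s|^2+s\,v^{k-2}|\nabla u|^2$. So the last integral is at most $\frac14\big(I+\int v^{k-2}dm\big)$. Since $\varepsilon\le\sqrt{E_0}$, choosing first $\theta$ and then $E_0$ small allows us to absorb $I$ on the left.
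\end{proof}

\medskip\noindent{\bf Step 3:} Two bounds that are uniform as $\delta\to0$.\medskip

\begin{lemma}\label{lem:bounds}
Let $O$ be the region between $A_1$ and $A_2$.
\begin{itemize}
\item[a)] Let $K\subset\{s<\sigma\}$ be compact and let $K^\varrho$ be its open $\varrho$-neighborhood. For all small $\delta$,
\[
m(K)\le C(n)(1+\sigma/\varrho)\vol(O\cap K^\varrho).
\]
\item[b)] If $\dist(A_1,A_2)<\sigma_0<\sigma$, there are an open set $B\Subset W\cap\{s<\sigma_0\}$ and $c_1>0$ such that $\int_Bg\,dV\ge c_1$ for all small $\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
a) Assume $4\delta\le\inf_{K^\sigma}s$, and let $z\in K$ with $|u(z)|\le\delta$. If a shortest segment from $z$ to $A_2$ met $A_1$ at a point $y$, then $d_2(z)\ge d_1(z)+s(y)\ge d_1(z)+4\delta$, which is false. The same holds with the indices exchanged, so $z\in O$. Define
\[
\psi=\mathbf 1_O\cdot\max\{1-\dist(\cdot,K)/\varrho,0\}\cdot\max\{s-2|u|,0\}.
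\]
This function is Lipschitz and has compact support disjoint from $A_1\cup A_2$. It satisfies $|\nabla\psi|\le8+\sigma/\varrho$ and $\psi\le4d_1$, and $\psi\ge s/2$ on $K\cap\{|u|\le\delta\}$.

The identities \eqref{eq:orth} hold a.e.\ outside $A_1\cup A_2$ and give $g|\nabla u|^2=2\langle\nabla G,\nabla d_1\rangle$. Using $-1\le G\le0$ and the Laplacian comparison $\triangle d_1\le n/d_1$, we obtain
\begin{align*}
m(K)\le4\int\psi\langle\nabla G,\nabla d_1\rangle\,dV
&=4\int\psi|G|\,\triangle d_1-4\int G\langle\nabla\psi,\nabla d_1\rangle\,dV\\
&\le4\int\Big(\frac{n\psi}{d_1}+|\nabla\psi|\Big)dV ,
\end{align*}
and the claim follows.

b) Take a geodesic segment of length less than $\sigma_0$ from $A_1$ to $A_2$ whose interior misses both sets. Along it $s<\sigma_0$ and $u$ changes sign. Let $B\Subset W\cap\{s<\sigma_0\}$ be a smooth connected neighborhood of a subarc on which $u$ changes sign. For small $\delta$, $G\circ u$ equals $-1$ on a fixed open subset of $B$ and $0$ on another. The $L^1$ Poincar\'e inequality on $B$ then bounds $\int_B|\nabla(G\circ u)|\,dV\le2\int_Bg\,dV$ from below.
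\end{proof}

\medskip\noindent{\bf Step 4:} Conclusion.\medskip

Now let $H>0$. As $X$ has bounded sectional curvature, there are a point $o$ and a smooth function $r$ with $r\ge1+\dist(o,\cdot)$ and $|\nabla r|+|\Hess r|\le C$, see \cite{Tam}. In $\R^{n+1}$ one can take $r=1+\sqrt{1+|x|^2}$. We apply Lemma \ref{lem:key} with
\[
k=2n+4,\qquad\varphi=\sigma-r/R,
\]
where $R$ is large and $\delta$ is small depending on $R$. The constants below do not depend on $R$. We have $E\le C/R$ and $K\subset B_{\sigma R}(o)$.

By \eqref{eq:mu}, $m\le Cg\mu$ on $W$, hence $\int v^kdm\le CI$. Lemma \ref{lem:key} and H\"older's inequality give
\[
I\le\frac CR\int v^{k-2}dm\le\frac CR\,I^{1-2/k}\,m(K)^{2/k}.
\]
Thus, by Lemma \ref{lem:bounds}\,a) with $\varrho=1$ and Bishop's volume comparison,
\[
I\le CR^{-k/2}m(K)\le CR^{-n-2}\vol\big(B_{\sigma R+1}(o)\big)\le C/R .
\]
On the other hand, fix $\sigma_0$ and $B$ as in Lemma \ref{lem:bounds}\,b). For large $R$ we have $v\ge(\sigma-\sigma_0)/2$ on $B$, and $s$ has a positive lower bound on $B$. So \eqref{eq:mu} gives $I\ge c\int_Bg\,dV\ge c\,c_1$, with $c>0$ independent of $R$. Letting $R\to\infty$ we reach a contradiction. This proves Theorem \ref{thm:closed}. \qed

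\section{Proof of Theorem \ref{thm:stoch}}

We use two known results. The first is the weak maximum principle of Pigola, Rigoli and Setti \cite{PRS}. It says that if $M$ is stochastically complete and $w\in C^2(M)$ is bounded above, then there are $x_j\in M$ with $w(x_j)\to\sup w$ and $\triangle_Mw(x_j)\le1/j$.

The second is White's strong barrier principle \cite[\S7]{Wh}. A closed set $Z\subset X$ is an \emph{$(n,H)$-set} if, whenever the restriction to $Z$ of a $C^2$ function $f$ has a local maximum at $y$, some $n$-plane $P\subset T_yX$ satisfies $\tr_P\Hess f\le H|\nabla f(y)|$. Suppose that such a set lies in a closed region whose boundary is smooth and connected, with mean curvature at least $H$ for the inner normal. The principle states that if $Z$ meets this boundary, then $Z$ contains it.

\medskip\noindent{\bf Step 1:} Proof of item a).\medskip

Let $Z$ be the closure of the image of $M$. We claim that $Z$ is an $(n,H)$-set. Let $f|_Z$ have a local maximum at $y$. After subtracting $\dist(\cdot,y)^4$ and modifying $f$ away from $y$, we may assume that $y$ is a strict global maximum on $Z$ and that every maximizing sequence in $Z$ converges to $y$. The weak maximum principle gives points $x_j\in M$ whose images tend to $y$ and at which
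\[
1/j\ge\triangle_Mf\ge\tr_{T_{x_j}M}\Hess f-H|\nabla f|.
\]
A subsequence of the tangent planes converges to the required plane $P$.

It follows that $Z$ is a $(-H)$-barrier at each of its points. Indeed, let $f$ be as in the definition of barrier and apply the claim to $f+jf^2$. We obtain planes $P_j$ with $\tr_{P_j}\Hess f+2j\,|df|_{P_j}|^2\le H$ at $y$. As $j\to\infty$ they converge to $\nabla f^\perp$, and $\tr_{\nabla f^\perp}\Hess f\le H$.

By Theorem \ref{thm:closed} with $\Gamma_1=\Gamma_2=\emptyset$, the closed sets $X\setminus\Omega$ and $Z$ cannot be disjoint. So $Z$ meets $N$, and $N\subset Z$ by the strong barrier principle. Finally, test the barrier property of $Z$ with the signed distance to $N$ that is negative in $\Omega$. This gives $H_N\le H$ at every point of $N$.

\medskip\noindent{\bf Step 2:} Proof of item b).\medskip

Let $d=\dist(\cdot,N)$ and choose $\tau>0$ with $2\Lambda\tau^2\le1/(2n)$. We show that $\min\{d,\tau\}^{1/(2n)}$ is superharmonic on $M$. This adapts an inequality of Colding and Minicozzi \cite{CM}, who proved that $d^{1/n}$ is superharmonic when $M$ and $N$ are minimal in $\R^{n+1}$ and $N$ is proper.

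Let $x\in M$ with $t=d(x)<\tau$, and let $\gamma\colon[0,t]\to X$ be a minimizing geodesic from $y\in N$ to $x$. Let $\beta\in[0,1]$ be the length of the component of $\gamma'(t)$ normal to $M$. Choose parallel orthonormal fields $E_1,\dots,E_n$ orthogonal to $\gamma'$ such that
\[
e_j=E_j(t)\ \ (j<n),\qquad e_n=\beta E_n(t)+\sqrt{1-\beta^2}\,\gamma'(t)
\]
is an orthonormal basis of $T_xM$. Put $\alpha=(n-1+\beta)/n$. Let $a_j$ be the affine functions on $[0,t]$ with $a_j(0)=\alpha$ for all $j$, $a_j(t)=1$ for $j<n$, and $a_n(t)=\beta$.

For small $\xi\in\R^n$, join $\exp^N_y(\alpha\sum\xi_jE_j(0))$ to $\exp^M_x(\sum\xi_je_j)$ by a smooth family of curves extending $\gamma$, whose variation fields have normal parts $a_jE_j$. Their length defines a smooth function $\ell\ge d$ on $M$ near $x$, with $\ell(x)=t$ and $|\nabla\ell|^2(x)=1-\beta^2$. The second variation formula gives
\[
\triangle_M\ell(x)=\sum_{j=1}^n\int_0^t\big(a_j'^2-a_j^2K_X(E_j,\gamma')\big)+\langle\vec H_M,\gamma'(t)\rangle-\alpha^2H_N(y).
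\]
The last two terms add up to at most $H(\beta-\alpha^2)\le0$, because $\alpha\ge(1+\beta)/2$. Next, $\sum_j\int a_j'^2=(1-\frac1n)(1-\beta)^2/t$. Finally,
\[
\sum_ja_j^2K_X(E_j,\gamma')=a_1^2\Ric_X(\gamma',\gamma')-(a_1^2-a_n^2)K_X(E_n,\gamma')\ge-2\Lambda(1-\beta).
\]
Since $(1-\beta)^2\le1-\beta\le1-\beta^2$, we get $\triangle_M\ell\le(1-\frac1{2n})|\nabla\ell|^2/\ell$ at $x$, that is, $\triangle_M\ell^{1/(2n)}(x)\le0$.

Thus the positive continuous function $\min\{d,\tau\}^{1/(2n)}$ is superharmonic in the barrier sense, hence in the sense of distributions \cite{Is}. If $M$ were recurrent, this function would be a positive constant. But $M$ would also be stochastically complete, so $\inf_Md=0$ by item a). This is a contradiction. \qed

\section{Proof of Theorem \ref{thm:min}}

We use Steps 1--3 of Section \ref{sec:main} with $A_1=M$, $A_2=N$ and $H=\Lambda=0$. Fix $\dist(M,N)<\sigma_0<\sigma_1<\sigma$ and take
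\[
k=3,\qquad\varphi=\sigma_1(1-|x|^2/R^2),\qquad\varrho=(\sigma-\sigma_1)/2 .
\]
Then $K\subset\overline B_R$, $E\le CR^{-2}$, and $s<\sigma$ on $K^\varrho$. For large $R$ and small $\delta$, Lemmas \ref{lem:key} and \ref{lem:bounds}\,a) give
\[
I\le CR^{-2}m(K)\le CR^{-2}\vol(O_\sigma\cap B_{R+\varrho}).
\]
Let $B$ and $c_1$ be as in Lemma \ref{lem:bounds}\,b). Since $v\ge(\sigma_1-\sigma_0)/2$ on $B$ for large $R$, it suffices to bound $\int_Bg\,d\mu+\int_Bg|\nabla s|^2dV$ from below, uniformly in $\delta$.

The points of $M$ that are nearest to some point of $B$ lie in a compact set $M_0\subset M$. Let $M_\tau\subset M_0$ be the subset where the second fundamental form has norm less than $\tau$. As $M$ is analytic, connected and not flat, we can fix $\tau>0$ with $\vol(M_\tau)\le c_1/2$. Let $B'$ be the set of points of $B$ having a nearest point in $M_\tau$.

Consider the normal segments $y+t\nu$ that issue from $M_\tau$, on either side, and realize the distance to $M$. Along almost every one of them, $du/dt=\langle\nabla u,\nabla d_1\rangle=|\nabla u|^2/2$, so $\int g|\nabla u|^2dt\le2$. If $\kappa_j$ are the principal curvatures at $y$, the Jacobian $\prod(1-t\kappa_j)$ is at most $1$, since its factors are non-negative with mean $1$. By the area formula,
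\[
\int_{B'}g|\nabla u|^2dV\le4\vol(M_\tau)\le2c_1 .
\]
Almost every point of $B\setminus B'$ is not a focal point of $M$. At such points we compare $d_1$ with the distance to a nearest sheet, and find that the density of $\mu_1$ is at least
\[
\sum_j\frac{\kappa_j}{1-d_1\kappa_j}=\sum_j\frac{d_1\kappa_j^2}{1-d_1\kappa_j}\ge c>0 .
\]
Here $c$ depends only on $\tau$, $B$ and $M_0$. By \eqref{eq:orth},
\[
4c_1\le\int_Bg\big(|\nabla s|^2+|\nabla u|^2\big)dV\le\int_Bg|\nabla s|^2dV+2c_1+\frac4c\int_Bg\,d\mu ,
\]
which is the required bound. \qed

\begin{appendices}
\section{}

In this appendix we prove Theorem \ref{thm:ex}. We push a highly branched cover of the unit sphere into the ball, and then resolve its branch points.

\medskip\noindent{\bf Step 1:} A branched cover.\medskip

Let $\mathbb D$ be the unit disc with its hyperbolic metric $g_h$, and let $P\subset\Sph^2$ be a finite set with at least four points. Uniformize the orbifold with cone points of order $3$ at $P$. This gives a holomorphic map $\pi\colon\mathbb D\to\Sph^2$, invariant under a cocompact Fuchsian group. Its critical points are exactly the points of $\pi^{-1}(P)$, each of local degree $3$. Write $g_\pi=\pi^*g_{\Sph^2}=\lambda^2g_h$.

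We claim that $\lambda\le1/4$ if $P$ is sufficiently dense. We may assume that $\lambda$ attains its maximum $\lambda_0$ at the origin. If $\lambda_0>1/4$, the map $z\mapsto\pi(z/(8\lambda_0))$ has spherical derivative at most $1/3$ on $\mathbb D$, and equal to $1/4$ at $0$. It therefore covers univalently a spherical disc of universal radius. This disc contains no point of $P$, which proves the claim. We fix such a set $P$.

The function $\rho_0=(1-|z|^2)^{1/2}$ satisfies $\triangle_{g_h}\rho_0=(|z|^2/4-1/2)\rho_0$. Hence
\begin{equation}\label{eq:rho0}
\triangle_{g_h}\rho_0+3\lambda^2\rho_0\le-\rho_0/16 .
\end{equation}
Moreover, the first two derivatives of $\log\rho_0$ are bounded with respect to $g_h$.

\medskip\noindent{\bf Step 2:} Correction at the critical points.\medskip

Near a critical point $b$, choose a coordinate $w$ such that $w^3$ is a stereographic coordinate centered at $\pi(b)$. By cocompactness there is $r_0>0$ such that the discs $\{|w|<r_0\}$ are uniformly separated, and all the following constants can be chosen independent of $b$. We have $g_\pi=J|dw|^2$ with $J\le C|w|^4$. The function $f=\rho_0/\rho_0(b)$ is bounded in $C^2$, and $\triangle_wf+3Jf\le-c_0<0$ by \eqref{eq:rho0}.

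Fix cut-off functions $\chi$ and $\zeta$, where $\chi=0$ on $[0,1]$, $\chi=1$ on $[2,\infty)$, and $\zeta$ is supported in $\{|w|<r_0\}$ and equals $1$ on $\{|w|\le r_0/2\}$. Define $\rho=\rho_0$ outside the discs, and $\rho=\rho_0(b)F$ inside them, where
\[
F=1+\chi(|w|/\delta)(f-1)-\sqrt\delta\,\zeta(w)\log(|w|^6+\delta^6).
\]
Then $F\to f$ uniformly as $\delta\to0$. Since
\[
\triangle_w\log(|w|^6+\delta^6)=\frac{36\,\delta^6|w|^4}{(|w|^6+\delta^6)^2},
\]
we find
\[
\triangle_wF+3JF\le
\begin{cases}
(C-9\delta^{-11/2})|w|^4&\text{if }|w|\le\delta,\\
C\delta^{-1}-c\,\delta^{-3/2}&\text{if }\delta\le|w|\le2\delta,\\
-c_0+C\sqrt\delta\,|\log\delta|&\text{if }|w|\ge2\delta .
\end{cases}
\]
Fix $\delta$ small. Then $\rho$ is positive and bounded, and $\triangle_{g_\pi}\rho+3\rho\le0$ away from the critical points. On $\{|w|<\delta\}$, $F$ is a fixed smooth function of $w^3$. Hence $|\nabla\rho|+|\Hess\rho|\le C\rho$ with respect to $g_\pi$, away from the critical points.

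Consequently, for small $\epsilon>0$, the map $x=(1-\epsilon\rho)\pi$ is a branched immersion into the open unit ball, with mean curvature
\[
2+\epsilon(\triangle_{g_\pi}\rho+2\rho)+O(\epsilon^2\rho^2)\in(0,2).
\]
Near each $b$ it is a triple cover of a smooth embedded disc whose mean curvature also lies in $(0,2)$.

\medskip\noindent{\bf Step 3:} Removal of the branch points.\medskip

Write this disc as the graph of a function $q(y)=O(|y|^2)$ over its tangent plane at $x(b)$. Let $\chi_1$ be a logarithmic cut-off with values in $[0,1]$, which vanishes near $0$, equals $1$ outside a small disc, and has $|y||\nabla\chi_1|+|y|^2|\nabla^2\chi_1|$ small. Where it differs from the original graph, the graph of $\chi_1q$ has mean curvature as close as we wish to $\chi_1$ times the original value at $x(b)$. So its mean curvature has absolute value less than $2$.

After this change, a neighborhood of $b$ covers a flat disc three times. We parametrize it by $\eta\mapsto(\eta^3,0)\in\mathbb C\times\R$ and replace it by
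\[
\eta\longmapsto(\eta^3,0)+\chi_2(\eta)\big(-3t^2\bar\eta,\ 3t\operatorname{Re}\eta^2\big),
\]
where $\chi_2$ is a compactly supported cut-off equal to $1$ near $0$. Where $\chi_2=1$, this is a piece of an Enneper surface, which is minimal and immersed. Elsewhere it converges smoothly to a flat immersion as $t\to0$. So for small $t>0$ it is an immersion with $|H_M|<2$.

We make these changes inside each disc $\{|w|<\delta\}$, so small that the surface stays in the open ball and that the areas of these discs stay uniformly bounded. The result is an immersed disc $M$ with $|H_M|<2$.

The discs $\{|w|<\delta\}$ are uniformly separated and have bounded hyperbolic diameter. Outside them, the metric of $M$ is uniformly equivalent to $g_h$. Hence an intrinsic ball of radius $r$ of $M$ lies in a hyperbolic ball of radius $C(1+r)$. So $M$ is complete, and its intrinsic balls have area $V(r)\le Ce^{Cr}$. A complete manifold with $\int^\infty r\,dr/\log V(r)=\infty$ is stochastically complete \cite[Thm.~9.1]{Gr}, and this finishes the proof. \qed
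\end{appendices}

\end{document}
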